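\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}

\title[Quantum scattering and the Berry--Tabor conjecture]{Quantum scattering on hyperboloids and the Berry--Tabor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We diagonalise the scattering matrix of a one-sheeted hyperboloid of any dimension and express its high-energy phases through abelian integrals. This extends to the integrable deformations of a quadric, which depend on a function of one variable.

Our main result is that for almost every such function, which may be taken real analytic, the energy levels of the deformed ellipsoid have Poisson statistics in each symmetry class. In particular, the level spacings are exponentially distributed. This proves the Berry--Tabor conjecture for a generic member of this family of geodesic flows, in all dimensions. We prove a Poisson law also for the scattering phases of the deformed hyperboloid.
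\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow on a quadric is a basic example of an integrable system. Jacobi solved it by separation of variables, and Moser \cite{Mo} and Kn\"orrer \cite{Kn} tied it to Neumann's problem on the sphere. Veselov and Wu \cite{VW} applied this theory to hyperboloids. They found which geodesics cross the neck and how the two asymptotic directions of a geodesic are related. They singled out quantum scattering as the main remaining problem, open already for surfaces, and doubted that it has a simple explicit solution.

Let $n\ge2$ and
$$
Q=\{x\in\R^{n+1}:(Bx,x)=1\},\qquad B=\operatorname{diag}(a_0^{-1},\dots,a_n^{-1}),
$$
where $a_0<a_1<\dots<a_n$, $a_1>0$ and $a_0\ne0$. This is an ellipsoid if $a_0>0$ and a one-sheeted hyperboloid if $a_0<0$. We study two questions about its Laplace--Beltrami operator.

\smallskip
{\it Question 1. Which waves pass through the neck of the hyperboloid, and what are the eigenvalues of the scattering matrix?}

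\smallskip
{\it Question 2. How are these eigenvalues, and the energy levels of the ellipsoid, distributed on the scale of their mean spacing?}

\smallskip
The first question is treated in Theorem \ref{scat}. The expected answer to the second is given by the conjecture of Berry and Tabor \cite{BT}: once the symmetries are removed, the levels of a \emph{generic} integrable system behave locally like a Poisson process.

To give a meaning to ``generic'' we include $Q$ in a family of integrable metrics. Let $L$ be the self-adjoint operator on $T_xQ$ with $(LX,Y)=(BX,Y)$. Its eigenvalues are Neumann's coordinates of the image of $x$ under Kn\"orrer's map. For a smooth positive function $f(u)$ on $[\min a_k^{-1},\max a_k^{-1}]$ put
\begin{equation}\label{gf}
g_f(X,Y)=(f(L)X,f(L)Y).
\end{equation}
This is a smooth metric on $Q$ with integrable geodesic flow, analytic if $f$ is. The choice $f=1$ gives the quadric itself. On the ellipsoid $f=\sqrt u$ gives the round sphere, and the metrics \eqref{gf} are the Liouville metrics studied by Itoh and Kiyohara \cite{IK}.

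Fix any such function $f_*$. Choose numbers $\epsilon_j>0$ with $\epsilon_j^{1/j}\to0$ and $\sum\epsilon_j\|B\|^j<\min f_*$, and let
\begin{equation}\label{random}
f_\omega(u)=f_*(u)+\sum_{j\ge1}\epsilon_j\omega_ju^j,
\end{equation}
where the $\omega_j$ are independent and uniformly distributed on $[-1,1]$. The perturbation is an entire function, as small as we please.

The reflections $x_k\mapsto-x_k$ preserve $g_f$. A function has \emph{parity} $\sigma\in\{0,1\}^{n+1}$ if they multiply it by $(-1)^{\sigma_k}$. On the ellipsoid let $\lambda_1^2\le\lambda_2^2\le\dots$ be the eigenvalues of $-\Delta$ on functions of parity $\sigma$. By Weyl's law the numbers $E_j=V\lambda_j^n$ satisfy $E_j\sim j$, where
$$
V=2^{-n-1}(2\pi)^{-n}\operatorname{vol}\{\zeta\in T^*Q:|\zeta|\le1\}.
$$

\begin{Theorem}\label{main}
Let $Q$ be an ellipsoid with the metric $g_{f_\omega}$. For almost every $\omega$ and every parity $\sigma$ the following holds. If $t$ is uniformly distributed on $[0,T]$, then the point process $\{E_j-t\}$ converges in distribution, as $T\to\infty$, to the Poisson process of intensity one. In particular, for all $s>0$,
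\begin{equation}\label{gaps}
\lim_{M\to\infty}\frac1M\,\#\{j\le M:E_{j+1}-E_j>s\}=e^{-s}.
\end{equation}
\end{Theorem}

Theorem \ref{phases} is the corresponding result for the scattering phases of the hyperboloid.

We know of no earlier example of a smooth Riemannian manifold for which the spacing law \eqref{gaps} has been proved; see \cite{Mar} for a survey of the conjecture. For flat two-dimensional tori the pair correlation was found by Sarnak \cite{Sa} for almost all tori, and by Eskin, Margulis and Mozes \cite{EMM} under a Diophantine condition. VanderKam \cite{Va} obtained finitely many higher correlations for tori of large dimension. Zelditch and Zworski \cite{ZZ} treated the pair correlation of the scattering phases in a two-parameter family of surfaces of revolution.

The closest work is that of Sinai \cite{Si}, Major \cite{Maj} and Minami \cite{Mi}. They proved a Poisson law for the lattice points in a thin strip along a random curve, which is a model for the spectrum of a Liouville surface (cf.\ \cite{KMS}). We take from them the idea of a random action function. Their curves, however, are not twice differentiable, and so do not come from smooth metrics. The roughness serves to control clusters of lattice points with nearly the same direction.

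Our proof avoids estimating such clusters. We divide the invariant tori into small cells, and count the \emph{cells} which contribute a level to a given window, instead of the levels. It is then enough to understand configurations of tori with at most one close pair. Their actions vary independently with $f$, because square roots of distinct square-free polynomials are linearly independent.

Sections 2 and 3 recall the classical and quantum separation of variables, and section 4 describes the scattering matrix. The independence of the actions is proved in section 5 and the Poisson law for lattice points in section 6. In section 7 we apply it to levels and phases.

\section{Jacobi's problem and its deformations}

Put $a(z)=\prod_{k=0}^n(z-a_k)$. The elliptic coordinates $z_1,\dots,z_n$ on $Q$ are defined by
\begin{equation}\label{ell}
1+\sum_{k=0}^n\frac{x_k^2}{z-a_k}=\frac{zU(z)}{a(z)},\qquad U(z)=\prod_{i=1}^n(z-z_i),
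\end{equation}
so that $x_k^2=a_kU(a_k)/a'(a_k)$. They identify each orthant of $Q$ with $I_1\times\dots\times I_n$. Here $I_i=[a_{i-1},a_i]$, except that $I_1=(-\infty,a_0]$ on the hyperboloid.

The vector $\partial/\partial z_i$ is proportional to $X=(z_i-B^{-1})^{-1}x$, and $BX=z_i^{-1}(X+Bx)$. As $Bx$ is normal to $Q$, it is an eigenvector of $L$ with eigenvalue $1/z_i$. Jacobi's formula for the induced metric therefore gives
\begin{equation}\label{metric}
g_f=\sum_{i=1}^n\frac{U'(z_i)}{p(z_i)}\,dz_i^2,\qquad p(z)=-\frac{4a(z)}{z\,f(1/z)^2}.
\end{equation}

To a covector $\zeta=\sum\zeta_i\,dz_i$ we attach the polynomial $P$ of degree $n-1$ with $P(z_i)=p(z_i)\zeta_i^2$. Its coefficients are commuting integrals of the geodesic flow, and $P=\lambda^2C$ with $\lambda=|\zeta|$ and $C$ monic. We identify monic polynomials with points of $\R^{n-1}$ by their coefficients, and put
$$
\Phi_C(z)=\frac{zC(z)}{a(z)},\qquad F_0(C)=\operatorname*{res}_{z=a_0}\Phi_C(z).
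$$
For $f=1$ this is Moser's generating function, and $F_0$ is the integral whose sign decides whether a geodesic crosses the neck \cite[Theorem 1.1]{VW}.

Call $C$ \emph{regular} if it has real roots $c_1<\dots<c_{n-1}$, different from all the $a_k$, and each of the sets
$$
\Gamma_i(C)=I_i\cap[c_{i-1},c_i],\qquad c_0=-\infty,\quad c_n=+\infty,
$$
has non-empty interior. Then $\Phi_C$ is negative inside $\Gamma_i$ and positive inside $I_i\setminus\Gamma_i$. The regular polynomials form an open set $\cR$, which does not depend on $f$. Almost every covector has $C\in\cR$, since the signs of the $p(z_i)$ alternate.

The \emph{actions} $J=(J_1,\dots,J_n)$ are the smooth functions on $\cR$ given by
\begin{equation}\label{action}
J_i(C)=\frac1{2\pi}\int_{\Gamma_i(C)}f(1/z)\sqrt{-\Phi_C(z)}\,dz.
\end{equation}
On the hyperboloid the integral over $\Gamma_1$ diverges. We define it as the limit, as $R\to\infty$, of the integral over $\Gamma_1\cap[-R,0]$ minus $2f(0)\sqrt R$. Note that \emph{the actions are linear in $f$}. Put
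$$
D(C)=\frac1n\Big|\det\Big(J,\frac{\partial J}{\partial C}\Big)\Big|
\qquad\text{or}\qquad
D(C)=\Big|\det\frac{\partial(J_2,\dots,J_n)}{\partial C}\Big|
$$
for the ellipsoid and the hyperboloid respectively.

\begin{prop}\label{jac}
We have $D>0$ on $\cR$. On the ellipsoid $\int_\cR D\,dC=V$.
\end{prop}

\begin{proof}
Let $P=\sum P_jz^j$ and $\zeta_i=\sqrt{P(z_i)/p(z_i)}$. On the ellipsoid
$$
\lambda J_i=\frac1\pi\int_{\Gamma_i}\zeta_i\,dz_i,\qquad
\frac{\partial\zeta_i}{\partial P_j}=\frac{z_i^j}{2p(z_i)\zeta_i}.
$$
Since $\zeta_i$ vanishes at the moving ends of $\Gamma_i$, we get
$$
\det\frac{\partial(\lambda J)}{\partial P}=\pi^{-n}\int_{\Gamma_1\times\dots\times\Gamma_n}\det\frac{\partial\zeta}{\partial P}\,dz.
$$
The integrand is a Vandermonde determinant times a function of constant sign, so the integral is not zero. In the coordinates $(\lambda^n,C)$ the Jacobian of $\lambda J$ has absolute value $D(C)$, whence $D>0$.

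Integrating the absolute value of the same identity over $\{\lambda\le1,\ C\in\cR\}$, we see that $\int D\,dC$ is $\pi^{-n}$ times the volume of $\{|\zeta|\le1,\ \zeta_1,\dots,\zeta_n>0\}$ over one orthant. This equals $V$.

On the hyperboloid the Vandermonde argument applies to $z_2,\dots,z_n$ and $P_0,\dots,P_{n-2}$.
\end{proof}

\section{Quantum separation of variables}

The material of this section is classical. By \eqref{metric} the Laplace--Beltrami operator is
$$
\Delta=\sum_{i=1}^n\frac{\cD_i}{U'(z_i)},\qquad \cD=p(z)\frac{d^2}{dz^2}+\frac12p'(z)\frac d{dz},
$$
where $\cD_i$ is $\cD$ acting in $z_i$. Since $\sum C(z_i)/U'(z_i)=1$, a product $\prod\psi_i(z_i)$ is annihilated by $\Delta+\lambda^2$ if its factors solve
\begin{equation}\label{ode}
\cD\psi+\lambda^2C(z)\psi=0.
\end{equation}
Near $a_k$ this equation is regular in the variable $\sqrt{|z-a_k|}$. Parity $\sigma$ imposes in this variable the Neumann condition if $\sigma_k=0$ and the Dirichlet condition if $\sigma_k=1$. We call $(\lambda,C)$ \emph{admissible} on a bounded interval $I_i$ if \eqref{ode} has a non-zero solution there which satisfies the conditions at both ends. We write $m_i$ for the number of its interior zeros.

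\begin{prop}\label{sep}
On the ellipsoid the non-zero eigenvalues $\lambda^2$ of parity $\sigma$, counted with multiplicity, correspond bijectively to the pairs $(\lambda,C)$, $\lambda>0$, which are admissible on all the $I_i$. Such a pair is determined by $m_1,\dots,m_n$.
\end{prop}

\begin{proof}
The operators
\begin{equation}\label{H}
H(t)=\sum_{i=1}^n\frac{U(t)}{(t-z_i)U'(z_i)}\,\cD_i=\operatorname{div}\circ\operatorname{adj}(t-L^{-1})\circ\operatorname{grad}
\end{equation}
are smooth and symmetric, and commute by the usual St\"ackel calculation (see \cite{MT}). The coefficient of $t^{n-1}$ is $\Delta$. Hence there is an orthonormal basis of smooth joint eigenfunctions of parity $\sigma$, with $H(t)\varphi=-P(t)\varphi$. Putting $t=z_i$ gives $\cD_i\varphi=-P(z_i)\varphi$. The boundary conditions then make $\varphi$ a product, determined by $P$ up to a factor.

Conversely, let $(\lambda,C)$ be admissible on all the $I_i$. On either side of $a_k$ the solution is $|z-a_k|^{\sigma_k/2}$ times a smooth function of $z$. This function is non-zero at $a_k$, and the equation determines its Taylor series from that value. After rescaling, the solutions thus glue to $\prod_k|z-a_k|^{\sigma_k/2}\,w(z)$ with $w$ smooth on $[a_0,a_n]$. By \eqref{ell} their product is a multiple of $\prod x_k^{\sigma_k}\det w(L^{-1})$, which is a smooth eigenfunction.

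Finally, suppose that two different polynomials $P,\tilde P$ have the same numbers $m_i$. By Sturm's comparison theorem $P-\tilde P$ vanishes inside each $I_i$. This is impossible, as its degree is less than $n$.
\end{proof}

We also need the Bohr--Sommerfeld rule to all orders.

\begin{prop}\label{BS}
Let $I_i$ be bounded, let $C$ range over a compact subset of $\cR$, and fix $j_0\ge0$. For large $\lambda$ the pair $(\lambda,C)$ is admissible on $I_i$ with $m_i$ zeros if and only if
\begin{equation}\label{bs}
\lambda J_i(C)+\sum_{j=0}^{j_0}\lambda^{-j}J_{i,j}(C)+r_i(\lambda,C)=m_i,
\end{equation}
where $r_i$ is continuous and $O(\lambda^{-j_0-1})$. For $f=f_\omega$ the coefficients $J_{i,j}$ are smooth in $(C,\omega_1,\dots,\omega_d)$ for every $d$. The bounds on their derivatives and on $r_i$ are uniform in $\omega$.
\end{prop}

Indeed, the substitution $z=a_{i-1}\cos^2t+a_i\sin^2t$ turns \eqref{ode} into a regular Sturm--Liouville problem. It has a single classically allowed interval $\Gamma_i$ and at most two turning points, which are simple and lie away from the ends. The solutions issuing from the two ends have Liouville--Green or Airy expansions to any order \cite[Chapters 10 and 11]{Ol}. The coefficients are given by quadratures, and the error bounds are uniform on families compact in $C^\infty$, such as \eqref{random}. Matching the Pr\"ufer angles of the two solutions inside $\Gamma_i$ gives \eqref{bs}. We shall never differentiate the remainder.

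\section{Quantum scattering}

Let $Q$ be the hyperboloid. Regard $z_2,\dots,z_n$ as elliptic coordinates of a point $y\in S^{n-1}$, that is, as the eigenvalues of the compression $L'$ of $\operatorname{diag}(a_1,\dots,a_n)$ to $T_yS^{n-1}$. Let $s=\pm\sqrt{a_0-z_1}$ have the sign of $x_0$. By \eqref{ell}, the formulas
$$
x_0=s\Big(\frac{|a_0|\det(L'-a_0)}{|a'(a_0)|}\Big)^{1/2},\qquad
x_j=y_j\Big(\frac{a_j(a_j-z_1)}{a_j-a_0}\Big)^{1/2},\quad j\ge1,
$$
identify $Q$ with $\R\times S^{n-1}$. With $r=f(0)|s|$ the metric \eqref{metric} on each end becomes
$$
g_f=(1+O(r^{-2}))\,dr^2+r^2(g_\infty+O(r^{-2})),\qquad
g_\infty=f(0)^{-2}\sum_{i\ge2}\frac{\tilde U'(z_i)}{p(z_i)}\,dz_i^2,
$$
where $\tilde U(z)=\det(z-L')$. The remainders are smooth in $(r^{-2},y)$, since all the terms are obtained from $dr^2$ and the round metric by inserting smooth functions of $L'$.

So $g_f$ is a scattering metric in the sense of Melrose \cite{Me}. For $k>0$ and a smooth function $\chi$ on the two spheres at infinity there is a unique solution of $(\Delta+k^2)\varphi=0$ of the form
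$$
\varphi=r^{-(n-1)/2}\big(e^{-ikr}\chi+e^{ikr}S(k)\chi+O(r^{-1})\big).
$$
This defines the unitary \emph{scattering matrix} $S(k)$.

On $I_1$ equation \eqref{ode} with $\lambda=k$ reads
\begin{equation}\label{radial}
\Big(\beta\frac d{ds}\Big)^2\psi+(-1)^{n-1}k^2C(a_0-s^2)\psi=0,\qquad
\beta(s)=\frac{\sqrt{|p(a_0-s^2)|}}{2|s|}.
\end{equation}
Here $\beta$ is smooth, even and positive, and $\beta\sim|s|^{n-1}/f(0)$. The function $\phi=\beta^{1/2}\psi$ satisfies
\begin{equation}\label{schr}
\phi''+(k^2V_1+V_0)\phi=0,
\end{equation}
where $V_1-f(0)^2$ and $V_0$ are even symbols of order $-2$, independent of $k$. Hence the solution of \eqref{radial} of parity $\sigma_0$ is, as $s\to+\infty$, a multiple of
$$
r^{-(n-1)/2}\big(\cos(kr+\pi\theta)+O(r^{-1})\big),\qquad \theta=\theta_{\sigma_0}(k,C)\in\R/\Z.
$$
We call $C$ a \emph{channel} of parity $\sigma$ at frequency $k$ if $(k,C)$ is admissible on $I_2,\dots,I_n$. This condition does not involve $\sigma_0$.

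\begin{Theorem}\label{scat}
For every $f$ and every $k>0$ the operator $S(k)$ has an orthonormal basis of eigenfunctions labelled by the parities $\sigma$ and the channels $C$. The eigenvalues are $\exp(2\pi i\theta_{\sigma_0}(k,C))$. For $C$ in a compact subset of $\cR$ and any $j_0$,
\begin{equation}\label{phase}
\theta_{\sigma_0}(k,C)=kJ_1(C)+\sum_{j=0}^{j_0}k^{-j}J_{1,j}(C)+O(k^{-j_0-1}),
\end{equation}
with the same smoothness and uniformity as in Proposition \ref{BS}. A wave sent from one end in such a channel passes through the neck with probability $1-O(k^{-\infty})$ if $F_0(C)>0$, and with probability $O(k^{-\infty})$ if $F_0(C)<0$.
\end{Theorem}

\begin{proof}
On $S^{n-1}$ replace \eqref{H} by
$$
\sum_{i\ge2}\frac{\tilde U(t)\,(\cD_i+k^2z_i^{n-1})}{(t-z_i)\tilde U'(z_i)}
=\operatorname{div}\circ\operatorname{adj}(t-L')\circ\operatorname{grad}+k^2\big(t^{n-1}-\tilde U(t)\big),
$$
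where the metric is $f(0)^2g_\infty$. The proof of Proposition \ref{sep} shows that the products $\chi=\prod_{i\ge2}\psi_i(z_i)$, taken over all channels and all $\sigma_1,\dots,\sigma_n$, are smooth and form an orthogonal basis. It also shows that a channel of given parity and frequency is determined by $m_2,\dots,m_n$.

Multiplying $\chi$ by the solution of \eqref{radial} of parity $\sigma_0$ gives a smooth solution of $(\Delta+k^2)\varphi=0$. Its asymptotics show that $(\chi,(-1)^{\sigma_0}\chi)$ is an eigenfunction of $S(k)$ with the stated eigenvalue. In particular the transmission probability is $\sin^2\pi(\theta_0-\theta_1)$.

The Liouville--Green expansions for \eqref{schr} are uniform up to $s=\infty$, since $V_1-f(0)^2$ and $V_0$ are symbols of order $-2$. Together with $\sqrt{V_1}\,|ds|=\frac12f\sqrt{-\Phi_C}\,|dz|$ this gives \eqref{phase}, in the same way as \eqref{bs}.

The sign of $F_0$ is that of $c_1-a_0$. If $c_1>a_0$, then $V_1>0$ on the whole line. To all orders the solutions are then $q^{-1/2}\exp(\pm i\int_0^sq)$ with $q$ real and even, so $\theta_0-\theta_1=\frac12+O(k^{-\infty})$. If $c_1<a_0$, then $s=0$ lies inside the forbidden region. At the turning point the even and the odd solution are proportional up to an exponentially small relative error, so $\theta_0-\theta_1=O(k^{-\infty})$.
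\end{proof}

For $f=1$ the actions are periods on the hyperelliptic curve $w^2=\Phi_C(z)$. After Kn\"orrer's substitution $u=1/z$, the derivatives of $J_1$ in the coefficients of $C$ become, up to a common factor, the components of the shift vector in \cite[Theorem 5.3]{VW}.

\section{Independence of the actions}

From now on $f=f_\omega$, the quadric is of either type, and $\Theta\subset\cR$ is a finite union of closed cubes. By \eqref{action}, $J$ is an affine function of $\omega$, with
\begin{equation}\label{dJ}
\frac{\partial J_i(C)}{\partial\omega_j}=\frac{\epsilon_j}{2\pi}\int_{\Gamma_i(C)}z^{-j}\sqrt{-\Phi_C(z)}\,dz.
\end{equation}
Fix $h_0>0$ smaller than the distance from $\Theta$ to the complement of $\cR$. Take $C_1,\dots,C_\ell\in\Theta$, a number $0\le h\le h_0$, and a polynomial $e$ of degree at most $n-2$ with $|e|=1$. Put $C_0=C_1+he$ and
\begin{equation}\label{tuple}
G=\Big(\frac{J(C_0)-J(C_1)}h,\ J(C_1),\dots,J(C_\ell)\Big)\in\R^{n(\ell+1)}.
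\end{equation}
For $h=0$ the first entry means the derivative $\partial_eJ(C_1)$.

\begin{prop}\label{indep}
For every $\ell$ there are $d$, $M$ and $c>0$ with the following property. Let $0<\rho\le1$, and suppose that $|C_s-C_{s'}|\ge\rho$ for all pairs $s<s'$ other than $(0,1)$. Then the matrix $G'_d=\partial G/\partial(\omega_1,\dots,\omega_d)$ satisfies $G'_dG_d'^{\,T}\ge c\rho^M$.
\end{prop}

\begin{proof}
We first show that the rows of the infinite matrix $\partial G/\partial\omega$ are independent. For $h>0$ they span the same space as the rows belonging to $J(C_0),\dots,J(C_\ell)$. So it is enough to treat $h=0$, with any number of distinct polynomials.

A linear relation between the rows says that a certain finite signed measure annihilates all polynomials in $u=1/z$. The variable $u$ ranges over a bounded set, so by the Weierstrass theorem the measure is zero. After cancelling $\sqrt{|z/a(z)|}$ we obtain, almost everywhere on each $I_i$,
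$$
\Big(\alpha_{i0}\frac e{2C_1}+\alpha_{i1}\Big)\mathbf 1_{\Gamma_i(C_1)}\sqrt{|C_1|}
+\sum_{s\ge2}\alpha_{is}\mathbf 1_{\Gamma_i(C_s)}\sqrt{|C_s|}=0,
$$
where the $\alpha_{is}$ are the coefficients of the relation. Square roots of distinct monic square-free polynomials are linearly independent over $\mathbb C(z)$, because they transform by distinct characters of the Galois group. Restricting the identity to a small subinterval of $\Gamma_i(C_s)$, we find that the coefficient of $\sqrt{|C_s|}$ vanishes. As $e/C_1$ is not constant, all the $\alpha_{is}$ are zero.

The parameters $(C_1,\dots,C_\ell,h,e)$ range over a compact semialgebraic set $\mathcal K$. In the $u$-plane the integral in \eqref{dJ} is half of a contour integral around a segment joining two branch points. So all entries of $\partial G/\partial\omega$ are holomorphic in one complex neighbourhood of $\mathcal K$.

The common zeros of the minors of order $n(\ell+1)$ of $G'_d$ form a sequence of analytic sets which decreases with $d$. Such a sequence is stationary on compact sets \cite[\S5.6]{GR}. Hence for some $d$ the analytic function $\det G'_dG_d'^{\,T}$ vanishes on $\mathcal K$ only where
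$$
\varpi=\prod_{s<s',\ (s,s')\ne(0,1)}|C_s-C_{s'}|^2
$$
does. By the \L ojasiewicz inequality \cite[Theorem 6.4]{BM} it is bounded below by a constant times a power of $\varpi$. The entries of $G'_d$ are bounded, so the claim follows.
\end{proof}

Taking $h=0$ and deleting the first $n$ rows, we get the same bound for $(J(C_1),\dots,J(C_\ell))$.

\section{A Poisson law for lattice points}

Let $N$ be a large real parameter. On a fixed neighbourhood of $[1,2]\times\Theta$ consider maps to $\R^n$ of the form
\begin{equation}\label{JN}
\cJ_N(\tau,C)=N^{-1}\mathcal E_N(\tau,C;\omega)+
\begin{cases}\tau^{1/n}J(C)&\text{for the ellipsoid,}\\
J(C)-(\tau,0,\dots,0)&\text{for the hyperboloid.}\end{cases}
\end{equation}
We assume that $\mathcal E_N$ and each of its derivatives in $\tau,C,\omega_1,\omega_2,\dots$ are bounded uniformly in $N$ and $\omega$. In both cases the Jacobian of $\cJ_N$ has absolute value $D_N=D(C)+O(1/N)$. By Proposition \ref{jac}, $\cJ_N$ is therefore uniformly bi-Lipschitz on balls of a fixed small radius. Put
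$$
Z_N=\{(\tau,C):N\cJ_N(\tau,C)\in\Z^n\}.
$$
Comparing the number of lattice points with the volume, we get
\begin{equation}\label{count}
\#\big(Z_N\cap([1,2]\times K)\big)=N^n\int_KD\,dC+O(N^{n-1})
\end{equation}
for $K=\Theta$ and for all cubes $K\subset\Theta$, uniformly in $K$ and $\omega$. Moving the boundary by $O(1/N)$ does not affect this estimate.

Fix a finite union $W$ of bounded intervals, of total length $|W|$. For $t\in[1,2]$ let
$$
X_K(t)=\#\{(\tau,C)\in Z_N:\ C\in K,\ N^n(\tau-t)\in W\},\qquad \mu_K=|W|\int_KD\,dC.
$$
Write $\mu=\mu_\Theta$, and let $\Pi_N$ be the measure of $\{t\in[1,2]:X_\Theta(t)=0\}$. All these quantities depend on $\omega$.

\begin{Theorem}\label{poisson}
If $\log N_j/\log j\to\infty$, then $\Pi_{N_j}\to e^{-\mu}$ for almost every $\omega$.
\end{Theorem}

Fix an integer $q\ge1$, and choose $d$ so that Proposition \ref{indep} holds for all $\ell\le4q$. Freeze the $\omega_j$ with $j>d$; all estimates will be uniform in them. Let $\E$ denote integration in $\omega_1,\dots,\omega_d$ against a probability density which is smooth on $\R^d$ and positive exactly on $(-1,1)^d$. It has the same null sets as the uniform distribution.

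Put $\delta=N^{-\kappa}$ and $\eta=\delta^{n-1}$, where $\kappa>0$ is small, depending on $q$. Take the cubes of the grid $\delta\Z^{n-1}$ which lie in $\Theta$, and shrink each about its centre to side $\delta-\delta^2$. We call these cubes \emph{cells}. There are $O(1/\eta)$ of them, their mutual distances are at least $\delta^2$, and they cover $\Theta$ up to measure $O(\delta)$. For a cell $K$ put
$$
\xi_K(t)=\min(X_K(t),1),
$$
and call $K$ \emph{occupied} at $t$ if $\xi_K(t)=1$.

\begin{Lemma}\label{occ}
Let $\Psi(\omega)\ge0$ be a fixed smooth function and let $\kappa$ be small enough. For $\ell\le4q$, distinct cells $K_1,\dots,K_\ell$ and any $t_1,\dots,t_\ell\in[1,2]$ we have, uniformly,
$$
\E\Big[\Psi\prod_{s=1}^\ell\xi_{K_s}(t_s)\Big]=\E\Big[\Psi\prod_{s=1}^\ell\mu_{K_s}\Big]+O(\eta^{\ell+1}).
$$
\end{Lemma}

\begin{proof}
Below $M$ denotes various exponents which do not depend on $\kappa$ or $N$.

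We begin with a general observation. Let $G$ be a map from $[-1,1]^d$ to a Euclidean space, bounded with all derivatives, such that $G'G'^{\,T}\ge\delta^M$. Let $\vartheta$ be a smooth function supported in the cube, also bounded with all derivatives. Then the image of $\vartheta\,d\omega$ under $G$ has a density $\varrho$ with bounded support and $\|\varrho\|_{C^1}=O(\delta^{-M})$. Indeed, the columns of $G'^{\,T}(G'G'^{\,T})^{-1}$ are vector fields which lift the coordinate fields. Integration by parts along them bounds the $L^1$ norm of each derivative of $\varrho$ by a power of $1/\delta$, and Sobolev's inequality applies. Consequently, if $\Lambda$ is a rectangular lattice with all spacings at most $b=O(1)$, then
\begin{equation}\label{riemann}
\operatorname{covol}(\Lambda)\sum_{y\in\Lambda}\varrho(y)=\int\vartheta\,d\omega+O(b\,\delta^{-M}).
\end{equation}

\emph{One point in each cell.} Write $X_s=X_{K_s}(t_s)$ and $\mathcal B_s=(t_s+N^{-n}W)\times K_s$. For $v=(v_1,\dots,v_\ell)\in\prod\mathcal B_s$ consider the map
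$$
G_v(\omega)=(\cJ_N(v_1),\dots,\cJ_N(v_\ell)).
$$
It satisfies the assumptions above by Proposition \ref{indep} with $\rho=\delta^2$. The term $N^{-1}\mathcal E_N$ is negligible here because $\kappa$ is small. Let $\varrho_v$ be the density of the image under $G_v$ of our probability measure multiplied by $\Psi\prod D_N(v_s)$. For each $y\in\R^{n\ell}$ we have the Kac--Rice formula
$$
\E\big[\Psi\cdot\#\{v:G_v(\omega)=y\}\big]=\int\varrho_v(y)\,dv.
$$
Its two sides are the two iterated integrals of the same measure on the manifold $\{(v,\omega):G_v(\omega)=y\}$. Sum over $y\in N^{-1}\Z^{n\ell}$ and use \eqref{riemann}. As $\mathcal B_s$ has volume $O(\eta N^{-n})$, we obtain
\begin{equation}\label{first}
\E\Big[\Psi\prod X_s\Big]=\E\Big[\Psi\prod\mu_{K_s}\Big]+O(\eta^\ell\delta^{-M}N^{-1}).
\end{equation}

\emph{A second point in one cell.} Suppose that $v_0=(\tau_0,C_0)$ and $v_1=(\tau_1,C_1)$ are different points of $Z_N\cap\mathcal B_1$. They correspond to different lattice points, so their distance is at least a constant times $1/N$. Since $\tau_0-\tau_1=O(N^{-n})$ and $n\ge2$, it follows that
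$$
h:=|C_0-C_1|\ge c/N
$$
with some $c>0$. For any $v_0,v_1\in\mathcal B_1$ which satisfy this inequality, and $v_s\in\mathcal B_s$, consider the map
$$
\omega\mapsto\Big(\frac{\cJ_N(v_0)-\cJ_N(v_1)}h,\ \cJ_N(v_1),\dots,\cJ_N(v_\ell)\Big).
$$
Up to translations and the factors $\tau_s^{1/n}$, it differs from \eqref{tuple} by $O(1/N)$ with all derivatives. This uses $|\tau_0-\tau_1|/h=O(1/N)$. So the observation applies to it as well.

All the points $v_0,\dots,v_\ell$ lie in $Z_N$ exactly when the value of this map lies in $(Nh)^{-1}\Z^n\times N^{-1}\Z^{n\ell}$. The linear change from $(\cJ_N(v_0),\dots,\cJ_N(v_\ell))$ to the new variables has determinant $h^{-n}$. By \eqref{riemann} with $b=1/(Nh)$, the Kac--Rice density summed over the lattice is thus
$$
O\Big(N^{n(\ell+1)}\Big(1+\frac{\delta^{-M}}{Nh}\Big)\Big).
$$
The integral of $1/h$ over $\{C_0\in K_1:h\ge c/N\}$ is $O(\log N)$. Hence
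\begin{equation}\label{second}
\E\big[X_1(X_1-1)X_2\cdots X_\ell\big]=O\big(\eta^{\ell+1}+\eta^\ell\delta^{-M}N^{-1}\log N\big),
\end{equation}
and likewise with any other index in place of $1$.

Finally, for non-negative integers $X_s$,
$$
0\le\prod_sX_s-\prod_s\min(X_s,1)\le\sum_sX_s(X_s-1)\prod_{s'\ne s}X_{s'}.
$$
The lemma follows from \eqref{first} and \eqref{second} once $\kappa$ is so small that $\delta^{-M}N^{-1}\log N\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Let $Y(t)=\sum_K\xi_K(t)$ be the number of occupied cells. By \eqref{count}, only $O(\delta N^n)$ of the points counted by the $X_\Theta(t)$ lie outside the cells. Each of them affects a set of $t$ of measure at most $|W|N^{-n}$. So
\begin{equation}\label{void}
\Pi_N=|\{t\in[1,2]:Y(t)=0\}|+O(\delta).
\end{equation}

The falling factorial $(Y)_\ell=Y(Y-1)\cdots(Y-\ell+1)$ is the sum of $\prod\xi_{K_s}$ over the ordered $\ell$-tuples of distinct cells. The corresponding sum of $\prod\mu_{K_s}$ is $\mu^\ell+O(\delta)$. Lemma \ref{occ} therefore gives $\E\,Y(t)^{4q}=O(1)$. For $\ell\le q$ put
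$$
S_\ell=\int_1^2(Y(t))_\ell\,dt.
$$
The lemma with $\Psi=\mu^\ell$ gives $\E[\mu^\ell S_\ell]=\E\mu^{2\ell}+O(\delta)$.

Now expand $S_\ell^2$ as an integral over $(t,t')$ of a sum over pairs of $\ell$-tuples. By the lemma, the pairs with no common cell contribute $\E\mu^{2\ell}+O(\delta)$ to $\E S_\ell^2$. The other pairs contribute at most
$$
\E\iint_{\mathcal O}Y(t)^\ell Y(t')^\ell\,dt\,dt',
$$
where $\mathcal O$ is the set of $(t,t')$ for which some cell is occupied at both $t$ and $t'$. By \eqref{count}, for every $\omega$,
$$
|\mathcal O|\le\sum_K\Big(\int_1^2X_K(t)\,dt\Big)^2=O(\eta).
$$
By the Cauchy--Schwarz inequality and the bound on $\E Y^{4q}$, this contribution is $O(\eta^{1/2})$. Altogether
$$
\E(S_\ell-\mu^\ell)^2=O(N^{-\kappa/2}).
$$
These bounds are summable along the sequence $N_j$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $\omega$ we have $S_\ell\to\mu^\ell$ along it for all $\ell\le q$.

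Integrate over $t$ the Bonferroni inequality
$$
\Big|\mathbf 1_{Y=0}-\sum_{\ell<q}\frac{(-1)^\ell(Y)_\ell}{\ell!}\Big|\le\frac{(Y)_q}{q!}.
$$
With \eqref{void} this gives $\limsup_j|\Pi_{N_j}-e^{-\mu}|\le2\mu^q/q!$ almost surely. Since $q$ was arbitrary, the theorem is proved.
\end{proof}

\section{Statistics of levels and phases}

We use Kallenberg's criterion \cite[Theorem 4.7]{Ka}. Point processes on $\R$ converge in distribution to the Poisson process of intensity $\nu$ if two conditions hold. First, the mean number of points in each bounded interval $I$ tends to $\nu|I|$. Second, the probability of having no point in $W$ tends to $e^{-\nu|W|}$, for each finite union $W$ of bounded intervals with rational ends. There are countably many such $W$, so the exceptional sets of $\omega$ may depend on $W$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\lambda=N\tau^{1/n}$, and call $(\tau,C)$ \emph{exact} if $(\lambda,C)$ is admissible on all the $I_i$. By Proposition \ref{BS} with $j_0=n$, the exact points near $[1,2]\times\Theta$ are the solutions of
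\begin{equation}\label{exact}
N\cJ_N(\tau,C)+r(\tau,C)\in\Z^n,
\end{equation}
where $\cJ_N$ has the form \eqref{JN}, and $r$ is continuous and $O(N^{-n-1})$.

Since $\cJ_N$ is locally bi-Lipschitz, each exact point lies within $O(N^{-n-2})$ of a point of $Z_N$. Conversely, by Brouwer's fixed point theorem each point of $Z_N$ has an exact point that close. It has only one, because the numbers $m_i$ determine the admissible pair. So passing from $Z_N$ to the exact points moves the numbers $N^n\tau=\lambda^n$ by $O(N^{-2})$, and adds or removes $O(N^{n-1})$ points at the boundary. This changes $\Pi_N$ by $o(1)$.

Write $T=N^n$ and $V_\Theta=\int_\Theta D\,dC$. By Proposition \ref{sep}, Weyl's law and \eqref{count}, there are $(V-V_\Theta+o(1))T$ eigenvalues with $\lambda^n\in[T,2T]$ and $C\notin\Theta$. Let $\pi(T)$ be the proportion of $t\in[T,2T]$ for which $t+W$ contains no $\lambda_j^n$. Then Theorem \ref{poisson} gives, almost surely along $T_j=e^{\sqrt j}$,
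$$
\limsup_j\big|\pi(T_j)-e^{-V_\Theta|W|}\big|\le|W|(V-V_\Theta).
$$
Let $\Theta$ run through a sequence exhausting $\cR$. Then $V_\Theta\to V$ by Proposition \ref{jac}, so $\pi(T_j)\to e^{-V|W|}$. As $T_{j+1}/T_j\to1$, the same limit holds for all $T\to\infty$. A dyadic decomposition replaces $[T,2T]$ by $[0,T]$.

The condition on the means is Weyl's law. Thus $\{\lambda_j^n-t\}$ tends to the Poisson process of intensity $V$, and rescaling gives the first claim.

Taking for $W$ an interval of length $s$, and using $E_j\sim j$, we get
$$
\frac1M\sum_{j\le M}\max(E_{j+1}-E_j-s,0)\longrightarrow e^{-s}.
$$
These functions of $s$ are convex and their limit is differentiable. Hence their right derivatives converge, which is \eqref{gaps}.
\end{proof}

On the hyperboloid there are infinitely many channels at each frequency, so one has to select a bounded set of them. Fix $\Theta$ as above and a parity $\sigma$. Let $\exp(2\pi i\theta^{(j)})$, $1\le j\le M(k)$, be the eigenvalues of $S(k)$ in the channels of parity $\sigma$ with $C\in\Theta$.

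\begin{Theorem}\label{phases}
Let $Q$ be a one-sheeted hyperboloid with the metric $g_{f_\omega}$. Then $M(k)\sim k^{n-1}\int_\Theta D\,dC$. Let $t$ be uniformly distributed on $[0,1]$, and let $\mathcal L_k(\omega)$ be the law of the point process
$$
\{M(k)(\theta^{(j)}+l-t):\ 1\le j\le M(k),\ l\in\Z\}.
$$
As $k\to\infty$, $\mathcal L_k(\omega)$ converges in probability to the law of the Poisson process of intensity one. Along any given sequence with $\log k_j/\log j\to\infty$ it converges for almost every $\omega$.
\end{Theorem}

\begin{proof}
Put $N=k$, and call $(\tau,C)$ exact if $C$ is a channel and $k\tau=\theta_{\sigma_0}(k,C)$ modulo $1$. By \eqref{phase}, and \eqref{bs} for $i\ge2$, the exact points again solve an equation \eqref{exact}, now with the second form of $\cJ_N$. The numbers $m_2,\dots,m_n$ determine the channel. So the exact points correspond to the points of $Z_N$ as in the previous proof.

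Each channel gives $k+O(1)$ exact points with $\tau\in[1,2]$, and the asymptotics of $M(k)$ follows from \eqref{count}. The numbers $N^n\tau$ are $k^{n-1}(\theta^{(j)}+l)$. If $t$ is uniform on $[1,2]$, then $kt$ is uniform modulo $1$ up to $O(1/k)$ in total variation. Theorem \ref{poisson} and Kallenberg's criterion now give the almost sure statement. Every sequence tending to infinity has a subsequence to which this statement applies, which implies convergence in probability.
\end{proof}

\section{Concluding remarks}

Theorem \ref{scat} applies to the hyperboloid itself, but Theorems \ref{main} and \ref{phases} say nothing about any particular $f$. The Poisson law for the undeformed quadrics remains open, even for almost all axes. Our argument uses more parameters as the order $q$ grows, and a quadric has only $n+1$ of them.

We have proved convergence in distribution, and make no claim about the correlation functions of the levels. These are sensitive to the rare clusters which the counting of occupied cells ignores. It would be interesting to know which of them have Poisson limits.

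Section 6 uses only the non-vanishing of the Jacobian $D$ and Proposition \ref{indep}. We expect it to apply to other separable systems which contain an arbitrary function, such as Liouville tori and the Neumann system with a general separable potential.

\end{document}
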